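\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\epsilon}
\newcommand{\Ires}{I_{\rm res}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Optimal Regularity of Resonant Spectral Submanifolds]{Optimal Regularity of Hyperbolic Resonant Spectral Submanifolds and Linearization Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Resonances, Spectral Submanifold, Smooth Linearization, Logarithmic Polynomial, Optimal Regularity}
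\subjclass[2020]{37D10, 37C05, 37C15}

\begin{abstract}
We determine the optimal regularity of the maps that parametrize and linearize a spectral submanifold at a resonant fixed point of a smooth map. The selected subspace may contain both stable and unstable directions, and Jordan blocks are allowed. A finite recursion defines, from the spectrum, a number $s_*$ such that a solution of class $C^s$ for all $s<s_*$ always exists, while a suitable polynomial map admits none for $s>s_*$. In particular, all smooth germs with a given hyperbolic linear part are $C^k$-linearizable if and only if $k<s_*$.\\
The solutions are built from logarithmic polynomials whose logarithmic variables come from a linear program. The same recursion yields the obstruction. We give closed formulas for contractions and in dimension three, where $s_*$ can be irrational although the ratios of the rates are rational.
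\end{abstract}

\maketitle

\section{Introduction}

Near a hyperbolic fixed point, a smooth map is topologically conjugate to its derivative, and the conjugacy can be chosen smooth if there are no resonances. With resonances, only finitely many derivatives of the conjugacy survive in general, and it is an old problem to say how many. The same question arises for invariant manifolds tangent to an invariant subspace of the derivative. The parameterization method \cite{CFL} treats both through one functional equation.

Let $\K$ be $\R$ or $\C$. A germ $f:(\K^D,0)\to(\K^D,0)$ will be called \emph{smooth} if it is $C^\infty$ for $\K=\R$ and holomorphic for $\K=\C$. Let $A=Df(0)$, let $X$ be an $A$-invariant subspace with inclusion $\iota$, and put $B=A|_X$. We look for a map $h$, defined near zero in $X$, that solves the \emph{invariance-linearization equation}
\begin{equation}\label{inv}
 f\circ h=h\circ B,\qquad h(0)=0,\qquad Dh(0)=\iota .
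\end{equation}
The regularity of $h$ is always understood in the real sense.

Kogelbauer and de la Llave \cite{KL} solved \eqref{inv} for analytic $f$, semisimple invertible $A$ and contracting $B$. Their solution is $C^s$ for all $s$ below an explicit number $D_\Lambda^{\rm opt}$, which they present as a lower bound. They list finite smoothness, Jordan blocks and mixed spectra as directions for further work. Here we treat $C^\infty$ maps, arbitrary Jordan structure and arbitrary hyperbolic $B$, and we find the exact threshold.

\subsection{Remarks on Earlier Work}

The non-resonant case is due to Sternberg \cite{St}, and Hartman \cite{Ha} showed that a quadratic resonance can prevent $C^1$ linearization of a saddle. Samovol \cite{Sa72} and Kondratiev and Samovol \cite{KS} gave sufficient conditions for $C^k$ linearization in the presence of resonances. Samovol's condition $S(k)$ asks that $k$ be smaller than one of the quotients in \eqref{samovol} below. For contractions, these are also the quotients that appear in \cite{KL}.

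Bronstein and Kopanskii \cite{BK90,BK94} found that $S(k)$ can be weakened at saddles by substitutions involving logarithms of sums of products of powers of the coordinates. The convex time functions of Section~\ref{sec_time} are a piecewise linear counterpart of such substitutions, and that idea is theirs. In the opposite direction, Samovol obtained criteria in the plane \cite{Sa89} and for $k=1$ \cite{Sa91}, as well as necessary conditions \cite{Sa95,Sa96}. We have not compared all these conditions with our index case by case, and they may contain special cases of either half of Theorem~\ref{main}. We know of no earlier determination of the threshold for saddles in arbitrary dimension.

Logarithmic linearizations of semisimple saddles were constructed by Bonckaert and Naudot \cite{BN}. Zhang and Zhang \cite{ZZ} proved that a $C^\infty$ hyperbolic germ has, for each $\alpha<1$, a linearization that is $\alpha$-H\"older together with its inverse. For maps of low regularity, where the loss has a different source, sharp results are known mainly in the plane \cite{Sto,ZZJ,TL}.

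We take from \cite{KL} the recursion in logarithmic polynomials and its support condition. The removal of a flat remainder goes back to Sternberg and Belitskii \cite{St,Be}. The contribution of this paper is the recursion of Definition~\ref{def_run}, together with the proof that it gives both the construction and the obstruction.

The set $\Ires$ of resonant indices and the \emph{regularity index} $s(n)$ are defined in Section~\ref{sec_not}. The index depends only on $n$ and on the moduli of the eigenvalues of $B$, and it satisfies $\max_jn_j\le s(n)\le|n|$. Our main result is the following.

\begin{theorem}\label{main}
Let $A\in GL(D,\K)$, and let $X$ be an $A$-invariant subspace such that $B=A|_X$ has no eigenvalue of modulus one. Assume $\Ires\ne\varnothing$ and put
\[
 s_*=\min_{n\in\Ires}s(n).
\]
\begin{enumerate}
\item[(i)] For every smooth $f$ with $Df(0)=A$, equation \eqref{inv} has a solution $h$ that belongs, on one neighborhood of zero, to $C^s$ for all $s<s_*$. It is approximated to every order by logarithmic polynomials. If $s_*>1$, then $h$ is a local embedding whose image is locally invariant and tangent to $X$.
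\item[(ii)] Suppose that $X$ has an $A$-invariant complement. Then there is a polynomial map $f$ with $Df(0)=A$ for which \eqref{inv} has no solution of class $C^s$ with $s>s_*$. If $s_*$ is an integer, there is no solution of class $C^{s_*}$ either.
\end{enumerate}
\end{theorem}

The complement required in (ii) exists if $A$ is semisimple or if $X$ is a sum of generalized eigenspaces. For $X=\R^D$ we obtain a spectral criterion for smooth linearization. Put $s_*=\infty$ if there are no resonances.

\begin{corollary}\label{cor_lin}
Let $A\in GL(D,\R)$ be hyperbolic and let $k\ge1$ be an integer. Every $C^\infty$ germ with linear part $A$ is $C^k$-conjugate to $A$ if and only if $k<s_*$. For $0<\alpha<1$, the corresponding statement in $C^{k,\alpha}$ is true if $k+\alpha<s_*$ and false if $k+\alpha>s_*$.
\end{corollary}

\begin{corollary}\label{cor_stable}
If $B$ is a contraction, with eigenvalue moduli $e^{-a_1},\dots,e^{-a_d}$, then
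\[
 s_*=\min_{n\in\Ires}\ \max_{\varnothing\ne S\subseteq\supp n}\frac{\sum_{j\in S}n_ja_j}{\max_{j\in S}a_j}=D_\Lambda^{\rm opt}.
\]
Thus the bound of \cite{KL} holds without analyticity or semisimplicity, and it is optimal for every linear part considered there.
\end{corollary}

\begin{remark}
At a saddle, $s_*$ is not given by quotients of this kind. For $A=\diag(\frac12,\frac14,4)$ they yield $3/2$, whereas $s_*=(3+\sqrt{17})/4\approx1.78$, see Example~\ref{ex_irr}.
\end{remark}

\begin{remark}
One has $s_*=1$ exactly when an eigenvalue of $A$ is the product of one stable and one unstable eigenvalue of $B$, see Example~\ref{ex_two}. In that case $h$ is differentiable at zero and H\"older with every exponent below one, but we do not claim that it is injective. For $X=\R^D$, such a homeomorphism is provided for each exponent by \cite{ZZ}.
\end{remark}

The proof rests on an alternative for the recursion. If it stops early, a linear program produces a logarithmic variable of the required regularity. If it runs to the end, averages of a hypothetical solution over small boxes are asymptotically independent of all side lengths, although the equation forces them to grow along orbits.

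Section~\ref{sec_not} fixes notation and defines $s(n)$, and Section~\ref{sec_time} constructs time functions. Approximate solutions are built in Section~\ref{sec_approx} and corrected in Section~\ref{sec_exist}. Section~\ref{sec_opt} proves optimality and the corollaries. Examples and open questions follow in Sections~\ref{sec_ex} and~\ref{sec_concl}.

\section{Notation and Basic Definitions}\label{sec_not}

For $s=k+\alpha$ with $0<\alpha<1$ we write $C^s=C^{k,\alpha}$. For integer $s$, the symbol $C^s$ has its classical meaning. The norm is $\|\cdot\|_s$, and $C^{s_*-}=\bigcap_{s<s_*}C^s$. On a ball or on the whole space we use the standard inequalities
\begin{equation}\label{interp}
 \|G\|_s\le C\|G\|_0^{1-s/s'}\|G\|_{s'}^{s/s'}\quad(s<s'),\qquad
 \|\Gamma\circ G\|_s\le C(1+\|G\|_s).
\end{equation}
In the second one, $\Gamma$ is $C^\infty$ and $C$ depends on $\Gamma$, $s$ and a bound for $\|G\|_0$. See \cite[Appendix A]{Ho}. The first inequality gives the following lemma at once.

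\begin{lemma}\label{summation}
Suppose that $\|G_k\|_0=O(\eta^k)$ for every $\eta>0$, and that for each $s<s_*$ there is $K_s$ with $\|G_k\|_s=O(K_s^k)$. Then $\sum_kG_k$ converges in $C^s$ for every $s<s_*$.
\end{lemma}

The letter $\chi$ denotes a $C^\infty$ cut-off with values in $[0,1]$, with small compact support, and equal to one near zero. Decompose $X=X_1\oplus\dots\oplus X_d$ according to the distinct moduli $e^{-a_1},\dots,e^{-a_d}$ of the eigenvalues of $B$, and write $x=(x_1,\dots,x_d)$. The index $j$ is \emph{stable} if $a_j>0$ and \emph{unstable} if $a_j<0$. A polynomial over $\K$ has \emph{multidegree} $n\in\mathbb N_0^d$ if it is homogeneous of degree $n_j$ in each $x_j$. Inequalities between multi-indices are componentwise.

\begin{definition}
A multi-index $n$ with $|n|\ge2$ is \emph{resonant} if some eigenvalue of $A$ is a product of $|n|$ eigenvalues of $B$, of which $n_j$ have modulus $e^{-a_j}$. Repetitions are allowed. The set of resonant indices is $\Ires$.
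\end{definition}

\subsection{The Regularity Index}

Fix $n\ne0$ and $s>0$, and put
\[
 J=\supp n,\qquad m_j=n_j|a_j|,\qquad c_j=s|a_j|.
\]
For $j\in R\subseteq J$, let $M_j(R)$ be the sum of the $m_l$ over $l\in R$ with $a_la_j>0$. Let $M'_j(R)$ be the sum over $l\in R$ with $a_la_j<0$.

\begin{definition}\label{def_run}
A \emph{run} for $(n,s)$ produces sets $J=R_0\supset R_1\supset\cdots$ and lines $\delta_j^q(\eps)=\kappa_j^q\eps-\pi_j^q$, $j\in R_q$. It starts with
\[
 \kappa_j^0=1,\qquad \pi_j^0=\max\{c_j-M_j(J),\,-M_j'(J)\}.
\]
Step $q\ge1$ is as follows. If $R_{q-1}=\varnothing$, the run is \emph{complete}. Otherwise let $\eps_q$ be the largest of the zeros of the lines $\delta_j^{q-1}$, $j\in R_{q-1}$. If $\eps_q\le0$, the run \emph{stops}. If $\eps_q>0$, choose an index $j_q$ whose line vanishes at $\eps_q$, and put $R_q=R_{q-1}\setminus\{j_q\}$. For $j\in R_q$ let $\delta=\delta_j^{q-1}(\eps_q)\ge0$ and
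\begin{equation}\label{recursion}
 \kappa_j^q=\max\left\{\frac{\delta+c_j}{\eps_q+M_j(R_q)},\ \frac{\delta}{\eps_q+M'_j(R_q)}\right\},\qquad \pi_j^q=\kappa_j^q\eps_q-\delta .
\end{equation}
The \emph{regularity index} of $n$ is
\[
 s(n)=\inf\{s>0:\ \text{some run for $(n,s)$ is complete}\}.
\]
\end{definition}

Thus $\delta_j^q$ is the steeper of the two lines joining $(\eps_q,\delta)$ to the \emph{pivots} $(-M_j(R_q),-c_j)$ and $(-M'_j(R_q),0)$. We denote by $p$ the number of indices that the run removes, and we set $\eps_0=\max_jc_j$.

\begin{lemma}\label{lem_run}
For $0\le q\le p$ and $j\in R_q$,
\begin{equation}\label{pivots}
 \pi_j^q+\kappa_j^qM_j(R_q)\ge c_j,\qquad \pi_j^q+\kappa_j^qM'_j(R_q)\ge0,
\end{equation}
with equality in at least one of the two. For $q\ge1$,
\begin{equation}\label{monotone}
 \kappa_j^q\ge\kappa_j^{q-1}\ge1,\qquad \pi_j^q-\pi_j^{q-1}=(\kappa_j^q-\kappa_j^{q-1})\eps_q,\qquad \eps_q\le\eps_{q-1}.
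\end{equation}
If $\varnothing\ne S\subseteq J$ contains only stable or only unstable indices, then
\begin{equation}\label{samovol}
 s(n)\ge\frac{\sum_{l\in S}m_l}{\max_{l\in S}|a_l|}.
\end{equation}
\end{lemma}

\begin{proof}
The inequalities \eqref{pivots} say that $\delta_j^q$ passes through one pivot and not above the other, which holds by construction. In particular, $\kappa_j^{q-1}$ equals one of the quotients in \eqref{recursion} with $R_{q-1}$ in place of $R_q$. The denominators do not increase when $j_q$ is removed, so $\kappa_j^q\ge\kappa_j^{q-1}$. The two lines meet at $\eps_q$, which gives the identity in \eqref{monotone}. Next, $\delta_j^q(\eps_q)\ge0$ gives $\eps_{q+1}\le\eps_q$, and clearly $\eps_1\le\eps_0$.

Let $s$ be at most the quotient in \eqref{samovol}, and let $j\in S$. As long as $S\subseteq R_q$, we have $c_j\le M_j(R_q)$, so both pivots lie on or above the diagonal. By induction, $\delta_j^q(\eps)\ge\eps$ on $[0,\eps_q]$. Hence $\delta_j^q$ has no positive zero, and no index of $S$ is ever removed.
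\end{proof}

In particular, $s(n)\ge\max_jn_j$. Once we know that $s(n)\le|n|$, it follows that the minimum defining $s_*$ is attained and involves only finitely many $n$.

\section{Preliminaries on Time Functions}\label{sec_time}

Think of $u_j$ as $-\log|x_j|$, so that $B$ acts by $u\mapsto u+a$. A resonant monomial $x^n$ is removed by a term $x^nT(u)$, where $T$ grows by one under $B$. Taking $s$ derivatives of this term in $x_j$ produces a factor $e^{su_j-n\cdot u}$, unless $T$ is locally independent of $u_j$. This motivates the following definition.

\begin{definition}
A \emph{time function} for $(n,s)$ is a Lipschitz function $T$ on $[0,\infty)^J$ with the following two properties. First, $T(u+ta)=T(u)+t$ whenever both points lie in the orthant. Second, $T(u+ze_j)=T(u)$ for all $z\ge0$ whenever $su_j>n\cdot u$.
\end{definition}

A time function for $(n,s)$ is also one for every smaller $s$.

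\subsection{Configurations on the Line}

Write $u_j=a_j(t-\tau_j)$. A \emph{configuration} $\tau\in\R^J$ is a family of points on the line. We require that some $t$ \emph{separates} it, meaning that $\tau_j\le t$ for stable $j$ and $\tau_j\ge t$ for unstable $j$. Then
\[
 n\cdot u=\Phi(\tau,t):=\sum_{l\in J}m_l|\tau_l-t|.
\]
We call $j$ \emph{free} at $(\tau,t)$ if $c_j|\tau_j-t|>\Phi(\tau,t)$, that is, if $su_j>n\cdot u$. \emph{Outward} means to the left for a stable point and to the right for an unstable one. Accordingly, the \emph{own endpoint} of an interval is the left one for stable $j$ and the right one for unstable $j$.

Fix a run. For a compact interval $I$ and $j\in R_q$, put
\[
 E(\tau,I)=\sum_{l\in J}m_l\dist(\tau_l,I),\qquad
 W_j^q(\tau,I)=\kappa_j^qE(\tau,I)-\pi_j^q|I|-c_j\dist(\tau_j,I).
\]
From the definitions and \eqref{monotone},
\begin{gather}
 W_j^0(\tau,\{t\})=\Phi(\tau,t)-c_j|\tau_j-t|,\label{W0}\\
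 W_j^{q-1}-W_j^q=(\kappa_j^q-\kappa_j^{q-1})\,(\eps_q|I|-E).\label{Wjump}
\end{gather}
We also use the following observation.

\smallskip
\noindent(S) \emph{Suppose that the points with index in $R_q$ lie at or beyond their own endpoints of $I$. Move one endpoint of $I$ into the interval, keeping these points fixed, and suppose that the other points remain in the interval. Then $W_j^q$ does not decrease, and for a suitable choice of the endpoint it stays constant.}
\smallskip

Indeed, $W_j^q$ changes at the rate $\pi_j^q+\kappa_j^qM_j(R_q)-c_j$ if the own endpoint of $j$ moves, and at the rate $\pi_j^q+\kappa_j^qM'_j(R_q)$ otherwise. So (S) is a restatement of \eqref{pivots}.

\subsection{Construction of Time Functions}

\begin{proposition}\label{prop_time}
If some run for $(n,s)$ stops, then there is a time function for $(n,s)$.
\end{proposition}

\begin{proof}
Here $R_p\ne\varnothing$, and $\pi_j^p\le0$ for $j\in R_p$. Replacing $a$ by $-a$ and $T$ by $-T$ if necessary, we assume that $R_p$ contains a stable index.

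Consider nested compact intervals $I_p\supseteq\dots\supseteq I_0$, with $I_q=[\ell_q,\ell'_q]$. They define a configuration $\hat\tau$ as follows. The point $\hat\tau_{j_q}$ is the own endpoint of $I_{q-1}$, and for $j\in R_p$ the point $\hat\tau_j$ is the own endpoint of $I_p$. Put $E_q=E(\hat\tau,I_q)$. Then $E_p=0$ and
\begin{equation}\label{Erec}
 E_{q-1}=E_q+(\ell_{q-1}-\ell_q)\sum_{l\in R_q,\,a_l>0}m_l+(\ell'_q-\ell'_{q-1})\sum_{l\in R_q,\,a_l<0}m_l .
\end{equation}
We call the family a \emph{chain} if
\begin{equation}\tag{$C_q$}
 E_{q-1}\le\eps_q|I_{q-1}|
\end{equation}
for $1\le q\le p$. These are linear inequalities in the endpoints.

Suppose that $(C_1),\dots,(C_q)$ hold, that $t\in I_0$ and that $j\in R_q$. Applying (S) and \eqref{Wjump} alternately, starting from \eqref{W0}, we get
\begin{equation}\label{verify}
 \Phi(\hat\tau,t)-c_j|\hat\tau_j-t|\ge W_j^0(\hat\tau,I_0)\ge\dots\ge W_j^q(\hat\tau,I_q).
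\end{equation}

A chain is \emph{admissible} for $\tau$ if each $\tau_j$ is equal to or outward of $\hat\tau_j$. Define
\[
 \Theta(\tau)=\min\{\ell_p:\ \text{the chain is admissible for }\tau\}.
\]
If $t$ separates $\tau$, the chain with all $I_q=\{t\}$ is admissible, so $\Theta(\tau)\le t$. Moreover, $\ell_p\ge\tau_j$ for a stable $j\in R_p$. Thus $\Theta$ is the value of a feasible, bounded linear program whose right-hand side is linear in $\tau$. It is therefore attained, convex and piecewise linear, and hence Lipschitz. Also, $\Theta(\tau+z\mathbf 1)=\Theta(\tau)+z$.

Let $j$ be free at $(\tau,t)$, and let $\tau'$ be obtained by moving $\tau_j$ outward. We claim that $\Theta(\tau')=\Theta(\tau)$. A chain admissible for $\tau$ is admissible for $\tau'$, so only $\Theta(\tau)\le\Theta(\tau')$ needs proof.

Take an optimal chain for $\tau'$ and replace each $I_q$ by the convex hull of $I_q\cup\{t\}$. No length decreases, and by \eqref{Erec} no $E_q$ increases. The result is again a chain admissible for $\tau'$, and $\ell_p\le t$ is unchanged. So we may assume that $t\in I_0$. If this chain is admissible for $\tau$, we are done.

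Otherwise $\hat\tau_j$ is strictly outward of $\tau_j$, while every other $\hat\tau_l$ lies between $\tau_l$ and $t$. Freeness implies $c_j>m_j$, so $j$ is also free at $(\hat\tau,t)$. If $j\in R_p$, this contradicts \eqref{verify}, because $W_j^p(\hat\tau,I_p)=-\pi_j^p|I_p|\ge0$. Hence $j=j_q$ for some $q\le p$.

Suppose that $j$ is stable; the unstable case is the same with right endpoints. Replace $\ell_i$ by $\max\{\ell_i,\tau_j\}$ for all $i<q$. The intervals remain nested and contain $t$, and $I_p$ is unchanged. In the new configuration $\hat\tau_j=\tau_j$, and every other $\hat\tau_l$ still lies between $\tau_l$ and $t$. So $j$ is still free at $(\hat\tau,t)$, and it remains to check the conditions $(C_i)$.

Those with $i>q$ are unaffected. For $i\le q$ we use induction on $i$. If $I_{i-1}$ has not changed, the points that moved have only come closer to it, so $(C_i)$ persists. If $I_{i-1}$ has changed, its left endpoint is $\hat\tau_j$. Since $j\in R_{i-1}$ and $(C_1),\dots,(C_{i-1})$ hold, \eqref{verify} gives
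\[
 0>\kappa_j^{i-1}E_{i-1}-\pi_j^{i-1}|I_{i-1}|\ge\kappa_j^{i-1}\bigl(E_{i-1}-\eps_i|I_{i-1}|\bigr).
\]
This yields $(C_i)$ and proves the claim. The required function is $T(u)=-\Theta(\tau)$ with $\tau_j=-u_j/a_j$.
\end{proof}

For $s>|n|$, a time function would be constant near $u=(1,\dots,1)$, which is impossible. So every run is then complete, and $s(n)\le|n|$.

\subsection{Runs at the Threshold}

\begin{lemma}\label{lem_threshold}
Let $s=s(n)$.
\begin{enumerate}
\item[(a)] There is a time function for $(n,s)$.
\item[(b)] There are an ordering $j_1,\dots,j_{|J|}$ of $J$ and a run for $(n,s)$ that removes $j_1,\dots,j_p$, with the following property. For $p\le q<|J|$, $j=j_{q+1}$ and $R_q=\{j_{q+1},\dots,j_{|J|}\}$,
\begin{equation}\label{critical}
 \pi_j^p\ge0,\qquad \kappa_j^pM_j(R_q)\le c_j .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider runs for exponents $s_k\to s$ that all remove the same indices in the same order. Each step of Definition~\ref{def_run} is continuous in the data as long as $\eps_q>0$. Hence these runs converge to a run for $s$, up to the first step at which the limit of $\eps_q$ is not positive. There the limit run stops.

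For $s_k\uparrow s$ all runs stop, and along a subsequence they have the same order of removal. The limit run then stops as well. Proposition~\ref{prop_time} gives (a).

For (b), take complete runs for exponents $s_k\to s$, with a common order $j_1,\dots,j_{|J|}$. Suppose that the limit run removes $p<|J|$ indices, since otherwise there is nothing to prove. Then $\eps_{p+1}(s_k)\to0$. Let $q\ge p$ and $j=j_{q+1}$. In the run for $s_k$ we have $\pi_j^q>0$, so the first inequality in \eqref{pivots} is an equality. Thus
\[
 \kappa_j^pM_j(R_q)\le\kappa_j^qM_j(R_q)<c_j .
\]
By \eqref{monotone}, also $\pi_j^p\ge\pi_j^q-\kappa_j^q\eps_{p+1}\ge-(c_j/m_j)\eps_{p+1}$. Now let $k\to\infty$.
\end{proof}

\section{Approximate Solution of the Invariance Equation by Logarithmic Polynomials}\label{sec_approx}

\subsection{Logarithmic Variables}

We first define a substitute for $-\log|x_j|$ that is adapted to Jordan blocks. For stable $j$ and $x_j\in X_j\setminus\{0\}$, put
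\[
 u_j(x_j)=a_j\sum_{k\ge1}\chi(B^{-k}x_j)-a_j\sum_{k\ge0}\bigl(1-\chi(B^kx_j)\bigr).
\]
For unstable $j$, use $B^{-1}$ and $|a_j|$ instead. The sums are locally finite, so $u_j$ is $C^\infty$, and in both cases $u_j(Bx_j)=u_j(x_j)+a_j$.

For stable $j$, every small $x_j\ne0$ equals $B^kx_j'$ with $k\ge0$ and $x_j'$ in a fixed compact subset of $X_j\setminus\{0\}$. Then $u_j=ka_j+O(1)$, and $\|B^{\pm k}|_{X_j}\|\le C(1+k)^De^{\mp ka_j}$. The unstable case is symmetric. Hence $u_j\to\infty$ as $x_j\to0$, and near zero
\begin{equation}\label{uest}
 |x_j|\le Cu_j^Ce^{-u_j},\qquad |D^ku_j|\le C_ku_j^{C_k}e^{ku_j}.
\end{equation}

By Dickson's lemma, $\Ires$ has finitely many minimal elements $n^{(1)},\dots,n^{(M)}$, and every resonant index dominates one of them. By Lemma~\ref{lem_threshold}(a), each pair $(n^{(l)},s_*)$ has a time function. Let $T_l$ be its convolution with a $C^\infty$ probability density supported in the unit ball. On $\{u_j>1\}$, the function $T_l$ has bounded derivatives of every positive order, and for some constant $C_0$,
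\begin{equation}\label{Tl}
 T_l(u+a)=T_l(u)+1,\qquad \partial_jT_l(u)=0\ \text{ if }\ s_*u_j>n^{(l)}\cdot u+C_0 .
\end{equation}
The \emph{logarithmic variables} are $\xi_l(x)=T_l(u(x))$. They satisfy $\xi_l(Bx)=\xi_l(x)+1$.

A \emph{logarithmic monomial} of multidegree $n$ is a product $P(x)Q(\xi(x))$. Here $P$ is a polynomial of multidegree $n$, and $Q$ is a polynomial in those $\xi_l$ for which $n^{(l)}\le n$. We extend it by zero to the points where $x_j=0$ for some $j\in\supp n$. A \emph{logarithmic polynomial} is a finite sum of such terms.

\begin{lemma}\label{lem_reg}
On a fixed ball about zero, every logarithmic monomial $G$ of multidegree $n$ belongs to $C^{s_*-}$. It satisfies $G=O(|x|^{|n|-\eta})$ for each $\eta>0$.
\end{lemma}

\begin{proof}
Write $G=P(x)F(u(x))$, where $F$ depends on the $u_j$ with $j\in\supp n$. All derivatives of $F$ grow at most polynomially. By \eqref{Tl}, $\partial_jF=0$ where $s_*u_j>n\cdot u+C_0$. The size estimate follows from $u_j\le C|\log|x_j||$, a consequence of \eqref{uest}.

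Let $\varphi$ be $C^\infty$ and nondecreasing, with $\varphi(v)=v$ for $v\le-1$ and $\varphi(v)=0$ for $v\ge1$. For large $L$ put
\[
 w_j=L+\varphi(u_j-L),\qquad G_L=P(x)F(w).
\]
Since $w_j=L$ near $x_j=0$, the function $G_L$ is $C^\infty$. It tends to $G$ pointwise as $L\to\infty$, and
\[
 \partial_LG_L=P(x)\sum_j\partial_jF(w)\,\bigl(1-\varphi'(u_j-L)\bigr).
\]
On the support of the $j$-th term we have $w_j\ge L-1$ and $s_*w_j\le n\cdot w+C_0$. Hence $n\cdot w\ge s_*L-C$ there.

By \eqref{uest}, $|x_i|\le CL^Ce^{-w_i}$, and $w_i\le L$. Therefore $|D^kP|\le CL^Ce^{kL-n\cdot w}$. The $k$-th derivatives of $w_i$ and of $\varphi'(u_i-L)$ are $O(L^{C_k}e^{kL})$. Consequently,
\[
 \|\partial_LG_L\|_k\le C_kL^{C_k}e^{(k-s_*)L}
\]
for every integer $k\ge0$. By interpolation, the same bound holds for every real $k\ge0$. So $G=G_{L_0}+\int_{L_0}^\infty\partial_LG_L\,dL$ converges in $C^s$ for $s<s_*$.
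\end{proof}

\subsection{Approximate Solutions}

Modifying $f$ away from zero, we regard it as a real $C^\infty$ diffeomorphism of $\K^D$ such that $f-A$ has compact support.

\begin{proposition}\label{prop_approx}
There are logarithmic polynomials $h^{(k)}$ of total degree $k$, with $h^{(1)}=\iota$, and a compactly supported $h_0\in C^{s_*-}$ such that, for every $N$,
\[
 h_0-\sum_{k\le N}h^{(k)}=O(|x|^N),\qquad f\circ h_0-h_0\circ B=O(|x|^N).
\]
\end{proposition}

\begin{proof}
We first treat $x$ and $\xi$ as independent variables. Let $\mathcal L_n$ be the space of $\K^D$-valued polynomials that have multidegree $n$ in $x$ and involve only the $\xi_l$ with $n^{(l)}\le n$. At multidegree $n$, with $|n|\ge2$, equation \eqref{inv} reads
\begin{equation}\label{cohom}
 A^{-1}h_n(Bx,\xi+\mathbf 1)-h_n(x,\xi)=Q_n(x,\xi).
\end{equation}
Here $Q_n$ is a sum of multilinear expressions in earlier terms $h_{n'}$ with $n'\le n$. So $Q_n\in\mathcal L_n$ by induction.

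Triangularize, over $\C$, the operator $P\mapsto A^{-1}P\circ B$ on polynomials of multidegree $n$. The left side of \eqref{cohom} becomes triangular with diagonal entries $\beta S-I$, where $S$ is the shift $\xi\mapsto\xi+\mathbf 1$. Each $\beta$ is a product of eigenvalues of $B$, with $n_j$ factors of modulus $e^{-a_j}$, divided by an eigenvalue of $A$.

If $\beta\ne1$, then $\beta S-I$ is invertible, because $S-I$ lowers the degree. If $\beta=1$, then $n$ is resonant, so at least one variable $\xi_l$ is available. After a linear change of variables, $S-I$ is the difference operator in one variable, which is onto. Hence \eqref{cohom} has a solution in $\mathcal L_n$. For $\K=\R$ we take its real part.

Put $h^{(k)}=\sum_{|n|=k}h_n(x,\xi(x))$. By Taylor's formula and Lemma~\ref{lem_reg}, the sum $\sum_{k\le N}h^{(k)}$ solves $f\circ h=h\circ B$ up to an error $O(|x|^N)$.

It remains to sum the series. For $s<s'<s_*$ and $\rho\le1$, Lemma~\ref{lem_reg} and \eqref{interp} give
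\[
 \|\chi(\cdot/\rho)h^{(k)}\|_s\le C\rho^{(k-1/2)(1-s/s')-s},
\]
with $C$ independent of $\rho$. Take $s=s_k=s_*(1-k^{-1/2})$. For large $k$, the exponent is positive when $s'$ is close to $s_*$. For such $k$ we can thus choose $\rho_k\le1$ with
\[
 \|\chi(\cdot/\rho_k)h^{(k)}\|_{s_k}\le2^{-k},\qquad |\chi(x/\rho_k)h^{(k)}(x)|\le2^{-k}|x|^{k-1}.
\]
Put $\rho_k=1$ for the remaining $k$. Then $h_0=\sum_k\chi(\cdot/\rho_k)h^{(k)}$ has the stated properties.
\end{proof}

\section{Proof of the Existence of Resonant Invariant Manifolds}\label{sec_exist}

Write $x=x^++x^-$ for the stable and unstable components. Choose a Euclidean norm and $\theta<1$ with $|Bx^+|\le\theta|x^+|$ and $|B^{-1}x^-|\le\theta|x^-|$. A function is \emph{$\pm$-flat} if it is $O(|x^\pm|^N)$, uniformly on $X$, for every $N$.

\begin{lemma}\label{lem_flat}
Fix a sign $\pm$. Let $v\in C^{s_*-}$ have compact support in $X$. Let $\Gamma(v,y)$ be $C^\infty$ and uniformly Lipschitz in $y$, and suppose that $\Gamma(v(\cdot),0)$ is $\pm$-flat. Then there is a compactly supported $\pm$-flat $H\in C^{s_*-}$ such that $H=\Gamma(v,H\circ B^{\pm1})$ near zero.
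\end{lemma}

\begin{proof}
Put $H_0=0$ and $H_{k+1}=\chi\,\Gamma(v,H_k\circ B^{\pm1})$. If $K$ is the Lipschitz constant, then for every $N$,
\[
 |H_{k+1}(x)-H_k(x)|\le K^k|H_1(B^{\pm k}x)|\le C_N(K\theta^N)^k|x^\pm|^N .
\]
All $H_k$ vanish outside $\supp\chi$. So they are uniformly bounded, their limit is $\pm$-flat, and $\|H_{k+1}-H_k\|_0=O(\eta^k)$ for every $\eta>0$. By \eqref{interp}, $\|H_{k+1}\|_s\le K_s(1+\|H_k\|_s)$ for each $s<s_*$. Lemma~\ref{summation} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(i)]
The defect $\mathcal E=f\circ h_0-h_0\circ B$ has compact support, lies in $C^{s_*-}$, and is $O(|x|^N)$ for every $N$. Let $\psi$ be $C^\infty$ on $X\setminus\{0\}$ and homogeneous of degree zero. Choose it equal to $0$ where $|x^+|\le|x^-|/2$ and equal to $1$ where $|x^-|\le|x^+|/2$.

Then $\mathcal E^+=\psi\mathcal E$ is $+$-flat and $\mathcal E^-=\mathcal E-\mathcal E^+$ is $-$-flat. The dyadic pieces $(\chi(2^kx)-\chi(2^{k+1}x))\mathcal E^+(x)$ have supremum $O(2^{-kN})$ for every $N$, and $C^s$ norm $O(2^{ks})$. So $\mathcal E^\pm\in C^{s_*-}$ by Lemma~\ref{summation}.

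Apply Lemma~\ref{lem_flat} with the sign $+$ and
\[
 v=(h_0,\mathcal E^+),\qquad \Gamma((z,e),y)=f^{-1}(f(z)-e+y)-z .
\]
Call the result $H^+$. Then $h_1=h_0+H^+$ satisfies $f\circ h_1-h_1\circ B=\mathcal E^-$ near zero. Apply the lemma again with the sign $-$ and
\[
 v=(h_1,\mathcal E^-)\circ B^{-1},\qquad \Gamma((z,e),y)=f(z+y)-f(z)+e .
\]
Call the result $H^-$. Then $h=h_1+H^-$ satisfies $f\circ h=h\circ B$ near zero.

The map $h$ lies in $C^{s_*-}$, and $h-h_0=O(|x|^N)$ for all $N$. In particular $h=\iota+O(|x|^{3/2})$, so $Dh(0)=\iota$. If $s_*>1$, then $h$ is $C^1$ and therefore a local embedding.
\end{proof}

\section{Proof of the Optimality of the Regularity Index}\label{sec_opt}

\subsection{Obstruction for the Cohomological Equation}

Fix $n$ with support $J$. Let $V=\bigoplus_{j\in J}V_j$ be a real Euclidean space on which $B$ acts, on each $V_j$, as $e^{-a_j}$ times an orthogonal map. Let $\mathcal D$ be a product of $|n|$ directional derivatives along complex eigenvectors of $B$, of which $n_j$ belong to $V_j\otimes\C$. Let $\mu$ be the product of the corresponding eigenvalues, so that $\mathcal D(g\circ B)=\mu(\mathcal Dg)\circ B$.

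\begin{proposition}\label{prop_obstr}
Let $s=s(n)$ and $\gamma>0$. Let $P$ be a complex-valued polynomial of multidegree $n$ on $V$ with $\mathcal DP\ne0$. Suppose that near zero
\begin{equation}\label{geq}
 g(Bx)-\mu g(x)=P(x)+O\Bigl(|x|^\gamma\prod_{j\in J}|x_j|^{n_j}\Bigr).
\end{equation}
Then $g$ is not $C^{s'}$ near zero for any $s'>s$. If $s$ is an integer, $g$ is not $C^s$ near zero.
\end{proposition}

\begin{proof}
Suppose otherwise. In both cases, the Taylor remainder of $g$ of degree $\lfloor s\rfloor$ is $o(|y|^s)$ in the increment $y$, uniformly near zero. After scaling $g$, the constant $\mathcal DP$ equals $\mu$. We use the run and the ordering of Lemma~\ref{lem_threshold}(b).

Below, $c$ and $C$ are positive constants and $\omega$ is a nonincreasing function tending to zero at infinity. They may change from line to line, and they may depend on the order of differentiation and on the number $b$ of Step 3. A bound involving $\omega(v)$ is asserted only for large $v$.

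\emph{Step 1: averages over boxes.} Choose a radial $C^\infty$ function $\phi_j$ supported in the unit ball of $V_j$, with integral one and with vanishing moments of orders $1,\dots,\lfloor s\rfloor$. A linear combination of dilates of a radial bump function will do. With $d_j=\dim V_j$ and all $u_j$ large, put
\[
 \phi_u(x)=\prod_{j\in J}e^{d_ju_j}\phi_j(e^{u_j}x_j),\qquad T(u)=\langle\mathcal Dg,\phi_u\rangle ,
\]
where $\mathcal Dg$ is a distribution. Each function $\partial_u^\beta\mathcal D\phi_u$ is supported in $\{|x_j|\le e^{-u_j}\}$ and has $L^1$ norm $O(e^{n\cdot u})$. Since the $\phi_j$ are radial, $\langle\mathcal D(g\circ B),\phi_u\rangle=\mu T(u+a)$. So \eqref{geq} gives
\[
 \bigl|\partial^\beta\bigl(T(u+a)-T(u)-1\bigr)\bigr|\le Ce^{-\gamma\min_ju_j}.
\]
Differentiating in $u_j$ replaces $\phi_j$ by $(d_j+x_j\cdot\nabla)\phi_j$, whose moments of orders $0,\dots,\lfloor s\rfloor$ all vanish. Further derivatives preserve this property. We may therefore subtract from $g$ its Taylor polynomial in $x_j$ at $x_j=0$, and we obtain
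\[
 |\partial^\beta\partial_jT(u)|\le\omega(u_j)\,e^{n\cdot u-su_j}.
\]

For an integer $t$ that separates $\tau$ and is far from all its points, put $\Theta_t(\tau)=t-T(u)$, where $u_j=a_j(t-\tau_j)$. We have shown that
\begin{align}
 |\partial^\beta\partial_j\Theta_t(\tau)|&\le\omega(|\tau_j-t|)\,e^{\Phi(\tau,t)-c_j|\tau_j-t|},\label{A}\\
 |\partial^\beta(\Theta_{t+1}-\Theta_t)(\tau)|&\le Ce^{-c\min_l|\tau_l-t|}.\label{B}
\end{align}
By definition,
\begin{equation}\label{C}
 \Theta_{t+1}(\tau+\mathbf 1)=\Theta_t(\tau)+1 .
\end{equation}
We will contradict \eqref{C} by showing that all first derivatives of $\Theta_t$ are small at certain configurations.

\emph{Step 2: transport of derivatives.} A \emph{state} is a pair $(\tau,I)$ in which every $\tau_j$ lies at or beyond its own endpoint of the interval $I$. It has \emph{level $q$} if $\tau_{j_1},\dots,\tau_{j_q}$ lie at their own endpoints. It then has every lower level as well. Let $t_I$ be the integer part of the midpoint of $I$, and for long $I$ put
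\[
 N_j^k(\tau,I)=\max_{|\beta|\le k}|\partial^\beta\partial_j\Theta_{t_I}(\tau)| .
\]

A \emph{$q$-move} of a state of level $q$ shifts one endpoint into the interval, together with those of $\tau_{j_1},\dots,\tau_{j_q}$ whose own endpoint it is. Denote by $(\tau^z,I^z)$ the state after a shift by $z$. The function $z\mapsto\partial^\beta\partial_j\Theta_{t_{I^z}}(\tau^z)$ is piecewise smooth. Its derivative is a signed sum of terms $\partial^\beta\partial_j\partial_{j_i}\Theta_{t_{I^z}}$ with $i\le q$. Its jumps are two units apart and have size $O(e^{-c|I^z|})$ by \eqref{B}. Hence
\begin{equation}\label{transport}
 N_j^k(\tau,I)\le N_j^k(\tau^Z,I^Z)+\sum_{i\le q}\int_0^ZN_{j_i}^{k+1}(\tau^z,I^z)\,dz+Ce^{-c|I^Z|}.
\end{equation}

\emph{Step 3: the indices removed by the run.} Write $E=E(\tau,I)$ and $\sigma_q=\eps_q|I|-E$, so that $\sigma_0\ge\dots\ge\sigma_p$. We prove the following for $0\le q\le p$, all $k$, and every fixed $b\ge0$.

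\smallskip
\noindent$(G_q)$ \emph{Let $j\in R_q$ and $y\ge0$. On states of level $q$ with $\sigma_q\ge y$ and $W_j^q\le b-y$, one has $N_j^k\le\omega(E+y)e^{-cy}$.}
\smallskip

First we note a consequence. Consider a state of level $q$ with $\sigma_q\ge0$, and let $1\le i\le q$. Then $\sigma_{i-1}\ge\sigma_q$ and $W_{j_i}^{i-1}=-\kappa_{j_i}^{i-1}\sigma_i\le-\sigma_q$. So $(G_0),\dots,(G_{q-1})$ imply
\begin{equation}\label{H}
 N_{j_i}^k\le\omega(E+\sigma_q)\,e^{-c\sigma_q},\qquad 1\le i\le q .
\end{equation}

To prove $(G_0)$, put $Y=E+y\le\eps_0|I|$. By (S) and \eqref{W0}, one endpoint $t^*$ of $I$ satisfies
\[
 \Phi(\tau,t^*)-c_j|\tau_j-t^*|=W_j^0(\tau,I)\le b-y .
\]
Let $\vartheta>0$ be a small constant, let $U\le\vartheta Y$ be large, and put $\Delta=U+\vartheta y$. Choose an integer $t\in I$ with $\Delta\le|t-t^*|\le\Delta+1$. It lies between $t^*$ and $t_I$, and
\[
 \Phi(\tau,t)-c_j|\tau_j-t|\le b-y+C(\Delta+1).
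\]
Since $\Phi(\tau,t)\ge E$, this also gives $c_j|\tau_j-t|\ge Y/2$ for large $Y$. Use \eqref{A} at $t$, and sum \eqref{B} over the integers between $t$ and $t_I$. The result is
\[
 N_j^k\le\omega(Y)e^{CU-y/2}+Ce^{-c(U+\vartheta y)}.
\]
Letting $U$ tend to infinity sufficiently slowly with $Y$ proves $(G_0)$.

Now let $q\ge1$ and assume the earlier statements. Fix $0<\vartheta\le\frac12$ with $(\kappa_j^q-\kappa_j^{q-1})\vartheta\le\frac12$. By (S), there is a $q$-move along which $W_j^q$ is constant. Along it $E$ does not decrease, and $\sigma_q$ decreases at a rate of at least $\eps_q$. Stop at the value $Z$ where $\sigma_q=\vartheta y$. At the final state, \eqref{Wjump} gives
\[
 W_j^{q-1}\le b-y/2\le b-\vartheta y,\qquad \sigma_{q-1}\ge\vartheta y,\qquad \eps_q|I^Z|\ge E+\vartheta y .
\]
In \eqref{transport}, bound the first term by $(G_{q-1})$ with $\vartheta y$ in place of $y$, and bound the integrals by \eqref{H}. All three terms are at most $\omega(E+y)e^{-cy}$. This proves $(G_q)$.

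\emph{Step 4: the remaining indices.} We prove the following for $p\le q\le|J|$.

\smallskip
\noindent$(K_q)$ \emph{For all $i\le q$, all $k$ and all $E_0$, one has $N_{j_i}^k\to0$ as $|I|\to\infty$, uniformly on states of level $q$ with $E\le E_0$.}
\smallskip

The statement $(K_p)$ follows from \eqref{H}. Assume $(K_q)$ with $q<|J|$. For $(K_{q+1})$ only $j=j_{q+1}$ needs proof. Take a state of level $q+1$ with $E\le E_0$. Perform the $q$-move that shifts the own endpoint of $j$ by a fixed large amount $Z$. At the final state, \eqref{critical} gives
\[
 W_j^p=\kappa_j^p\bigl(E+M_j(R_q)Z\bigr)-\pi_j^p|I^Z|-c_jZ\le\kappa_j^pE_0 .
\]
Moreover $E(\tau^Z,I^Z)\ge m_jZ$, and $\sigma_p\ge0$ there once $I$ is long enough. Apply $(G_p)$ with $y=0$ and $b=\kappa_j^pE_0$. It bounds the first term in \eqref{transport} by $\omega(m_jZ)$, where $\omega$ does not depend on $Z$. By $(K_q)$, the other terms tend to zero as $|I|\to\infty$. Since $Z$ is arbitrary, $(K_{q+1})$ follows.

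Finally, let $\tau$ have all its points at their own endpoints of a long interval $I$. For $0\le z\le1$, the state $(\tau+z\mathbf 1,I+z)$ has level $|J|$ and $E=0$. By $(K_{|J|})$ and \eqref{B}, the function $z\mapsto\Theta_{t_{I+z}}(\tau+z\mathbf 1)$ has derivative $o(1)$ and one jump of size $o(1)$, as $|I|\to\infty$. By \eqref{C}, its total increment is one. This is a contradiction.
\end{proof}

\subsection{Proof of the Main Theorem and the Corollaries}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
Choose $n\in\Ires$ with $s(n)=s_*$, and let $\mu$ be an eigenvalue of $A$ that realizes the resonance. Put $Z=\bigoplus_{j\in J}X_j$. By hypothesis, $Z$ has an invariant complement $Z'$.

Let $V_j\subseteq X_j$ be the largest subspace on which $B$ is semisimple. In a suitable Euclidean norm, $B|_{V_j}$ is $e^{-a_j}$ times an orthogonal map. Let $\mathcal D$ be formed with eigenvectors for the factors of the resonant product. For $\K=\C$, use the holomorphic directional derivatives.

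Let $Z_\mu=Z'$ if $\mu$ is an eigenvalue of $A|_{Z'}$, and $Z_\mu=Z$ otherwise. Take a nonzero $\K$-linear map $\zeta:Z_\mu\to\C$ with $\zeta A=\mu\zeta$. Take a polynomial $P:Z\to Z_\mu$ of multidegree $n$ with $\mathcal D(\zeta\circ P)\ne0$. It exists because $\mathcal D$ is a nonzero operator of multidegree $n$, and for $\K=\R$ the real polynomials span the complex ones. Define
\[
 f(z+z')=A(z+z')+P(z),\qquad z\in Z,\ z'\in Z'.
\]
Suppose that $h$ solves \eqref{inv} and has one of the excluded regularities. Write $h|_Z=h_Z+h_{Z'}$. Since $Dh_Z(0)=I$, the map $h_Z$ has a local inverse of the same class.

If $Z_\mu=Z'$, then $h_Z$ commutes with $B$. Hence $g=\zeta\circ h_{Z'}\circ h_Z^{-1}$ satisfies $g\circ B-\mu g=\zeta\circ P$.

If $Z_\mu=Z$, then $|n|\ge3$. Indeed, by hyperbolicity, a product of two eigenvalues of $B$ cannot have the modulus of one of its factors. So two factors lie on the same side of the unit circle, and $s_*>1$ by \eqref{samovol}. Thus $g=\zeta\circ h_Z^{-1}$ has a derivative that is H\"older with some exponent $\gamma>0$, and $Dg(0)=\zeta$. From $g(Bx+P(x))=\mu g(x)$ we get
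\[
 g(Bx)-\mu g(x)=-\zeta(P(x))+O\bigl(|x|^\gamma|P(x)|\bigr).
\]
In both cases, the restriction of $g$ to $V$ contradicts Proposition~\ref{prop_obstr}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_lin}]
The non-resonant case is Sternberg's theorem \cite{St}: a non-resonant hyperbolic $C^\infty$ germ is $C^\infty$-linearizable. Otherwise, apply Theorem~\ref{main} with $X=\R^D$ and use the inverse function theorem. The normalization in \eqref{inv} is no restriction. If $h$ is any $C^1$ conjugacy, then $Dh(0)$ commutes with $A$, and $h\circ Dh(0)^{-1}$ solves \eqref{inv}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_stable}]
By \eqref{samovol}, $s(n)$ is at least the stated maximum. Let $s$ exceed this maximum, and let $j$ be the index of largest $a_j$ in a nonempty $R_q$. Then $c_j>M_j(R_q)$. Since $M_j'=0$, we have $\pi_j^0\ge0$. If $\kappa_j^q>1$, then $\pi_j^q>0$ by \eqref{monotone}. If $\kappa_j^q=1$, then $\pi_j^q\ge c_j-M_j(R_q)>0$ by \eqref{pivots}. So the run cannot stop.

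The maximum is attained at a set of the form $\{j\in\supp n:a_j\le r\}$. Hence grouping eigenvalues of equal modulus does not change it, and the formula agrees with that of \cite{KL}.
\end{proof}

\begin{remark}
Every run is complete for $s>s(n)$, however ties are broken. Otherwise, Proposition~\ref{prop_time} and the proof of Lemma~\ref{lem_reg} would give a function $g=x^n\xi$ contradicting Proposition~\ref{prop_obstr} for $B=\diag(e^{-a_j})$. Since every run stops for $s<s(n)$, the index can be computed by bisection.
\end{remark}

\begin{remark}
Suppose that $s_*$ is attained at an outer resonance, that is, $\mu$ is an eigenvalue of $A$ on the complement of $X$. Let $P$ take its values in that complement. Then every invariant graph over $X$ yields a solution of $g\circ B-\mu g=\zeta\circ P$. So in this case the obstruction applies to the invariant manifold itself, and not only to its parametrization.
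\end{remark}

\section{Examples and Counterexamples}\label{sec_ex}

By \eqref{monotone}, $\pi_j^q$ is nondecreasing in $q$. Hence an index with $\pi_j^0>0$ is always removed.

\begin{example}\label{ex_two}
Let $J$ consist of one stable index $1$ and one unstable index $2$. For $s>\max\{n_1,n_2\}$, both numbers $\pi_j^0=c_j-m_j$ are positive. Together with \eqref{samovol}, this gives $s(n)=\max\{n_1,n_2\}$. In particular $s(n)=1$ for $n=(1,1)$, while every other $n$ with $|n|\ge2$ has $s(n)>1$ by \eqref{samovol}. Corollary~\ref{cor_lin} thus contains Samovol's theorem on $C^1$ linearization \cite{Sa72} and the obstruction found by Hartman \cite{Ha}.
\end{example}

\begin{example}[Three moduli]\label{ex_three}
Let $J=\{1,2,3\}$ with $a_2>a_1>0>a_3$. Up to time reversal, this is the only case in dimension three not yet covered. The best bound from \eqref{samovol} is $s_0=\max\{n_1,\,n_2+m_1/a_2,\,n_3\}$. We claim that $s(n)$ is the infimum of those $s>s_0$ for which
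\begin{equation}\label{three}
 (c_1-m_1)\max\{c_2-m_1-m_2,\ c_3-m_3\}>m_1\min\{m_3,\ m_1+m_2-c_1\}.
\end{equation}
Denote the maximum by $\Pi$ and the minimum by $\beta$. For $s>s_0$ we have $\pi_2^0,\pi_3^0>0$ and $\pi_1^0=-\beta$. So the run is complete if and only if the index $1$ is removed. If $\beta<0$, it is removed and \eqref{three} holds. Let $\beta\ge0$. Then $\eps_1=\Pi$ and $\delta_1^0(\eps_1)=\Pi+\beta$.

If $3$ is removed first, the line $\delta_1^1$ passes through the origin with slope $1+\beta/\Pi$. After the removal of $2$, the line acquires a positive zero exactly when $c_1/m_1>1+\beta/\Pi$.

If $2$ is removed first, the line $\delta_1^1$ passes through $(-m_1,-c_1)$. It has a positive zero under the same condition. If that condition fails, the removal of $3$ either leaves the line unchanged or makes it pass through the origin, and the run stops. In both cases the condition is \eqref{three}.
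\end{example}

\begin{example}[An irrational threshold]\label{ex_irr}
Let $A=\diag(\frac12,\frac14,4)$, so that $a=(1,2,-2)\log2$. The only resonant index with all $n_j\le1$ is $n=(1,1,1)$, and every other one has $s(n)\ge2$. For $n=(1,1,1)$ we have $s_0=3/2$, and \eqref{three} becomes $2(s-1)^2>3-s$. Therefore
\[
 s_*=\frac{3+\sqrt{17}}4 .
\]
Every $C^\infty$ germ with linear part $A$ has a linearization of class $C^{1,\alpha}$ for all $\alpha<(\sqrt{17}-1)/4$. The map
\[
 f(x,y,z)=\Bigl(\frac x2+xyz,\ \frac y4,\ 4z\Bigr)
\]
has none for any larger $\alpha$. Using $(s_*-1)(s_*-\frac12)=1$, one checks directly that
\[
 T(u)=\frac1{\log2}\min\Bigl\{u_1,\ \bigl(s_*-\tfrac12\bigr)u_2+(s_*-1)u_3\Bigr\}
\]
is a time function for $(n,s_*)$. Its second branch mixes a stable and an unstable coordinate, which accounts for the gain over $3/2$.
\end{example}

\section{Conclusion and Further Perspectives}\label{sec_concl}

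For a hyperbolic subspace with an invariant complement, the regularity that can be guaranteed in \eqref{inv} is the minimum of $s(n)$ over the resonant indices. It does not depend on the Jordan structure, and it is the same for $C^\infty$ maps and for polynomial ones. For integer smoothness classes the answer is complete.

Several questions remain open. When $s_*$ is not an integer, we have not decided whether a solution exists in the H\"older class $C^{s_*}$ itself. The number $s_*$ is a threshold for the class of all maps with a given linear part, and an individual map can do better when resonant coefficients vanish. Our expansions are asymptotic, whereas those of \cite{KL} converge in the analytic, semisimple, stable case. Finally, it would be interesting to find the threshold for maps of class $C^r$ in arbitrary dimension, which would connect the present result with the planar theory of \cite{Sto,TL}.

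\end{document}
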